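\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}
\usepackage{cleveref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hq}{\mathbb{H}}
\newcommand{\qi}{\mathbf{i}}
\newcommand{\qj}{\mathbf{j}}
\newcommand{\qk}{\mathbf{k}}
\newcommand{\Sp}{\mathcal{S}}
\newcommand{\I}{\mathrm{I}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\dif}{\mathrm{d}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title{The first eigenspinor and surfaces with prescribed mean curvature half-density}
\author{Claude}
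\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A solution of the Dirac equation yields a surface with prescribed conformal structure and mean curvature half-density, provided that it has neither zeros nor periods. We show that for every metric on the sphere the first eigenspinor has no zeros and yields a surface which bounds an immersed ball. As a result, $f\mapsto H^2\,\I$ is a bijection from Alexandrov embedded mean convex spheres, up to similarity, onto all Riemannian metrics on the sphere, up to scale.

In arbitrary genus we prove that a metric on the boundary of a handlebody is a constant multiple of $H^2\,\I$ for a flat metric with mean convex boundary if and only if its conformal class bounds a mean convex metric of nonnegative scalar curvature. The flat metric is unique up to scaling and diffeomorphism. The proofs rest on a nodal theorem for the Dirac operator, which also bounds the multiplicity of every eigenvalue on a closed surface.
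\end{abstract}

\section{Introduction}
The spinor representation turns the construction of surfaces in $\R^3$ into a linear problem (we recall it in \cref{sec:prelim}; see \cite{Friedrich,KPP} for more). Let $M$ be a closed oriented surface with a spin structure and a metric $h$. A solution of
\[D\phi=\lambda\phi,\qquad \lambda>0,\]
defines a closed $\R^3$-valued $1$-form. Away from the zeros of $\phi$, a primitive $f$ of this form is an immersion whose first fundamental form $\I$ and mean curvature $H$ satisfy
\begin{equation}\label{eq:problem}
H>0,\qquad H^2\,\I=\lambda^2h .
\end{equation}
Choosing $h$ therefore means choosing a conformal structure and, up to one constant factor, a positive mean curvature half-density $H\lvert\dif f\rvert$. The idea that a shape can be recovered from these data underlies the algorithms of Crane, Pinkall and Schr\"oder \cite{CPS1,CPS2} and the discrete theory of Hoffmann and Ye \cite{HY}.

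The representation is not an existence theorem, however. The spinor may vanish, the form may have periods, and every eigenvalue contributes its own surfaces. One would like an analogue of the solution of Weyl's problem \cite{Nirenberg}, or of its version for hyperbolic manifolds with convex boundary \cite{Labourie,Schlenker}: a geometric class of surfaces which is parametrized exactly by the data. The uniqueness half is known. Hijazi and Montiel \cite{HM} showed that a mean convex boundary always belongs to the first eigenvalue and is determined by $H^2\,\I$. (For arbitrary immersed tori even $\I$ and $H$ together do not suffice \cite{BHS}.) On the existence side, eigenspinors have no zeros for generic $h$ \cite{Hermann}, zeros and multiplicities are bounded in terms of the Willmore energy \cite{Ammann,FLPP}, and Anderson \cite{Anderson} obtained branched conformal spheres whose mean curvature is prescribed up to three parameters. As far as we know, no earlier result produces an immersion satisfying \eqref{eq:problem} for an arbitrary metric, even on the sphere.

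In this paper we solve the existence problem. We start in \cref{sec:zeros} with bounds for the number of zeros of an eigenspinor and for the multiplicity of an eigenvalue. Like Cheng's bounds for the Laplacian \cite{Cheng}, they depend only on the genus and on the position of the eigenvalue in the spectrum. On the sphere they say that the first eigenspinor is unique and nowhere zero. In \cref{sec:handlebody} we extend the nonvanishing to spinors on the boundary of a handlebody, twisted by flat bundles over the handlebody.

\Cref{sec:realization} contains the main result, \cref{thm:main}: \emph{a metric $h$ on the boundary of a handlebody satisfies \eqref{eq:problem} for some flat metric on the handlebody if and only if some metric of nonnegative scalar curvature has mean convex boundary conformal to $h$.} The flat metric is unique up to scaling and diffeomorphism, and it is found by minimizing the first Dirac eigenvalue over all monodromies. In genus zero and one the condition holds for every $h$. In positive genus our proof uses a connectedness theorem of Carlotto and Li \cite{CL}.

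Finally, \cref{sec:spheres} treats the sphere, where no holonomy occurs. There we obtain a one-to-one correspondence between all Riemannian metrics and the mean convex spheres in $\R^3$ that bound immersed balls, and it follows that the space of these surfaces has the homotopy type of $\mathrm{SO}(3)$.

\section{Preliminaries:\\Quaternionic description of spinors}\label{sec:prelim}
All objects are smooth unless stated otherwise, and convergence means smooth convergence on compact sets. The mean curvature is the average of the principal curvatures, the unit ball has $H=1$ with respect to its outer normal, and \emph{mean convex} means $H>0$.

Let $M$ be a closed connected oriented surface of genus $g$ with a spin structure and a metric $h$. As in \cite{HY} we regard the spinor bundle $\Sp$ as a bundle with fibre $\Hq$. In a local frame, an oriented orthonormal basis $e_1,e_2$ and a formal unit normal $\nu$ act by left multiplication with $\qi,\qj,\qk$, while scalars act from the right. We put $\langle\phi,\psi\rangle=\overline\phi\psi$. The Dirac operator
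\[D\phi=\nu\cdot(e_1\cdot\nabla_{e_1}\phi+e_2\cdot\nabla_{e_2}\phi)\]
is elliptic and self-adjoint. It anticommutes with $\nu$, and for a function $v:M\to\Hq$ it satisfies
\begin{equation}\label{eq:leibniz}
D(\phi v)=(D\phi)v+\sum_a\nu\cdot e_a\cdot\phi\;\dif v(e_a).
\end{equation}
The operator $D'$ of a conformal metric $e^{2u}h$ is given by
\begin{equation}\label{eq:conformal}
D'(e^{-u/2}\phi)=e^{-3u/2}D\phi .
\end{equation}
Spinor bundles of nearby metrics are identified in the usual way, so that $D$ depends continuously on $h$.

Right multiplication by $\qi$ makes $\Sp$ a complex bundle. Its Hermitian product $(\phi,\psi)$ is the complex part of $\langle\phi,\psi\rangle$, and $(\phi\qj,\psi\qj)=\overline{(\phi,\psi)}$. We split $\phi=\phi_++\phi_-$ according to the orthogonal decomposition into the lines
\[\Sp^\pm=\{\phi\mid\nu\cdot\phi=\mp\phi\,\qi\}.\]
Both $D$ and right multiplication by $\qj$ exchange $\Sp^+$ and $\Sp^-$. For a complex function $v$ write $\bar\partial v=\dif v(e_1)+\qi\,\dif v(e_2)$ and $\partial v=\dif v(e_1)-\qi\,\dif v(e_2)$. Then \eqref{eq:leibniz} becomes
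\begin{equation}\label{eq:cleibniz}
D(\phi_+v)=(D\phi_+)v+e_2\cdot\phi_+\,\bar\partial v,\qquad
D(\phi_-v)=(D\phi_-)v+e_2\cdot\phi_-\,\partial v .
\end{equation}
The following lemma is the spinor representation \cite{Friedrich,KPP}.

\begin{lemma}\label{lem:weierstrass}
Let $D\phi=\lambda\phi$ with $\lambda>0$. Then the $1$-form $\omega_\phi(X)=\langle\phi,X\cdot\phi\rangle$ with values in $\im\Hq=\R^3$ is closed. Where $\phi\ne0$, a primitive $f$ is an immersion with unit normal $n=\langle\phi,\nu\cdot\phi\rangle/\lvert\phi\rvert^2$ and
\[\I=\lvert\phi\rvert^4h,\qquad H=\lambda\lvert\phi\rvert^{-2}.\]
\end{lemma}
\begin{proof}
At a point where the frame is parallel we have
\[\dif\omega_\phi(e_1,e_2)=2\im\langle\phi,D\phi\rangle=0,\qquad
\Delta_hf=-2\im\langle\phi,\nu\cdot D\phi\rangle=-2\lambda\lvert\phi\rvert^2n .\]
The map $X\mapsto\overline\phi X\phi$ is a rotation followed by scaling with $\lvert\phi\rvert^2$. This gives $\I$ and $n$, and $\Delta_\I f=-2Hn$ gives $H$.
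\end{proof}

\section{The zeros of an eigenspinor}\label{sec:zeros}
Fix an eigenvalue $\lambda>0$ of $D$. Let $V$ be its eigenspace and $m=\dim_\Hq V$ its multiplicity. The projection $\phi\mapsto\phi_+$ maps $V$ isomorphically onto the eigenspace $V_+$ of $D^2$ on $\Sp^+$ with eigenvalue $\lambda^2$, so $\dim_\C V_+=2m$.

\begin{definition}
The \emph{index} $\ell$ of $\lambda$ is the number of eigenvalues of $D^2$ on $\Sp^+$ which are smaller than $\lambda^2$, counted with complex multiplicity. Equivalently,
\[\ell=\dim_\Hq\ker D+2\sum_{0<\mu<\lambda}\dim_\Hq\ker(D-\mu).\]
\end{definition}

On Lipschitz sections of $\Sp^+$ we consider the Hermitian form
\begin{equation}\label{eq:Q}
Q(s)=\int_M\lvert Ds\rvert^2-\lambda^2\lvert s\rvert^2 .
\end{equation}
Its null space is $V_+$, and any subspace on which $Q\le0$ has dimension at most $\ell+2m$. Hence a complex space $T$ of sections satisfies
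\begin{equation}\label{eq:minmax}
\dim_\C T\le\ell\qquad\text{if }Q|_T\le0\text{ and }T\cap V_+=0 .
\end{equation}
Meromorphic functions are classical test functions for the Laplacian \cite{YY}. Here we let their poles cancel against the zeros of an eigenspinor.

\begin{lemma}\label{lem:test}
Let $\phi\in V$, and let $u$ be a meromorphic function whose poles are simple and lie at zeros of $\phi$. Then:
\begin{enumerate}
\item The section $\phi_+u$ is Lipschitz.
\item Away from the poles, $(D^2-\lambda^2)(\phi_+u)=\lambda\,e_2\cdot\phi_-\,\partial u$. In particular $\phi_+u\notin V_+$ unless $\phi=0$ or $u$ is constant.
\item $Q\big((\phi\qj)_+u\big)=-Q(\phi_+u)$.
\end{enumerate}
\end{lemma}
\begin{proof}\mbox{}
\begin{enumerate}
\item Take a conformal coordinate $z$ centred at a pole and trivialize $\Sp^+$ there. We have $\phi_+(0)=0$ and $D\phi_+(0)=\lambda\phi_-(0)=0$. By \eqref{eq:cleibniz} the $\bar z$-derivative of $\phi_+$ vanishes at $0$. So the smooth function $\phi_+$ has the form $az+O(\lvert z\rvert^2)$, and $\phi_+/z$ has bounded gradient.
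\item By \eqref{eq:cleibniz}, $D(\phi_+u)=\lambda\phi_-u$. Applying $D$ once more gives the formula. If its right side vanishes and $u$ is not constant, then $\phi_-=0$ and hence $\phi_+=\lambda^{-1}D\phi_-=0$.
\item We have $Q(\phi_+u)=\lambda^2\int_M\lvert u\rvert^2(\lvert\phi_-\rvert^2-\lvert\phi_+\rvert^2)$. Replacing $\phi$ by $\phi\qj$ exchanges $\lvert\phi_+\rvert$ and $\lvert\phi_-\rvert$.\qedhere
\end{enumerate}
\end{proof}

\begin{theorem}\label{thm:nodal}
Let $\lambda>0$ be a Dirac eigenvalue of index $\ell$ on a closed Riemannian spin surface of genus $g$. Let $d\le g+1$ be the least degree of a nonconstant meromorphic function on the surface.
\begin{enumerate}
\item A nonzero eigenspinor for $\lambda$ has at most $2\ell+g$ zeros.
\item The multiplicity of $\lambda$ satisfies $m\le\ell+d$.
\end{enumerate}
\end{theorem}
\begin{proof}\mbox{}
\begin{enumerate}
\item Let $\phi\ne0$ vanish at $k$ distinct points. The meromorphic functions with at most simple poles at these points form a space of dimension at least $k+1-g$. Let $L$ be a complement of the constants in it. The Hermitian forms $u\mapsto Q(\phi_+u)$ and $u\mapsto Q((\phi\qj)_+u)$ on $L$ are negatives of each other. So one of them is nonpositive on a subspace of dimension at least $(k-g)/2$. By \cref{lem:test} and \eqref{eq:minmax} we get $(k-g)/2\le\ell$.
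\item Let $u$ have degree $d$. After a M\"obius transformation its poles are simple. The eigenspinors vanishing at these $d$ points form a quaternionic space $V_0$ with $\dim_\C V_0\ge2(m-d)$. The Hermitian form $\phi\mapsto Q(\phi_+u)$ on $V_0$ changes sign under $\phi\mapsto\phi\qj$, so its positive and negative indices agree. It is therefore nonpositive on a complex subspace of dimension at least $m-d$, and again \cref{lem:test} and \eqref{eq:minmax} apply.\qedhere
\end{enumerate}
\end{proof}

The sphere carries no harmonic spinors, so its first positive eigenvalue $\lambda_1(h)$ has index zero.

\begin{corollary}\label{cor:sphere}
For every metric on $S^2$ the first eigenspinor is unique up to a constant quaternionic factor, and it has no zeros.
\end{corollary}

\begin{remark}
The multiplicity bound is also sharp for the first eigenvalue on tori, where $d=2$. The square torus with the spin structure that is antiperiodic along both sides has $\ell=0$ and $m=2$. The hexagonal torus with the periodic spin structure has $\ell=1$ and $m=3$.
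\end{remark}

\section{The Dirac operator on the boundary of a handlebody}\label{sec:handlebody}
From now on $M$ is the boundary of an orientable handlebody $N$, and its spin structure is induced by a fixed one on $N$. Choose $g$ disjoint discs which cut $N$ into a ball. Their boundaries $c_1,\dots,c_g$ cut $M$ into a planar surface $M'$ with boundary circles $c_i^\pm$. Let $\beta_i$ be a function on $M'$ which equals $1$ near $c_i^+$ and vanishes near all other boundary circles.

The free group $\Gamma=\pi_1(N)$ acts on the universal cover $\tilde N$. The boundary $\tilde M$ of $\tilde N$ is a tree of copies of $M'$. Hence it is connected, and its first homology is generated by the lifts of the $c_i$.

\subsection{Twisted Spinors and Ground States}
\begin{definition}
A \emph{twisted spinor} of rank $r$ with monodromy $\sigma\in\mathrm U(r)^g$ is a row $\psi$ of $r$ spinors on $M'$ whose continuation across $c_i$ obeys $\psi|_{c_i^+}=\psi|_{c_i^-}\,\sigma_i$. A \emph{quaternionic twisted spinor} with monodromy $\rho\in(S^3)^g$, where $S^3\subset\Hq$, is a single spinor $\phi$ on $M'$ obeying $\phi|_{c_i^+}=\phi|_{c_i^-}\,\rho_i$.
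\end{definition}

A twisted spinor is a section of $\Sp\otimes E$ for a flat Hermitian bundle $E$ which extends over $N$. We also view it as an equivariant row of spinors on $\tilde M$. If $\phi$ is a quaternionic twisted spinor, then $(\phi,\phi\qj)$ is a twisted spinor of rank two.

\begin{definition}
Let
\[\Lambda(h)=\inf_s\frac{\lVert Ds\rVert_{L^2}}{\lVert s\rVert_{L^2}},\]
where $s$ runs through the nonzero twisted spinors with values in $\Sp^+$, of all ranks and monodromies. A \emph{ground state} is a nonzero quaternionic twisted spinor $\phi$ with $D\phi=\Lambda(h)\phi$.
\end{definition}

We will use three simple facts.
\begin{itemize}
\item $\Lambda$ is upper semicontinuous, being an infimum of continuous functions of $h$.
\item If a nonzero quaternionic twisted spinor satisfies $D\phi=\lambda\phi$ with $\lambda\ge0$, then $\lambda\ge\Lambda(h)$. To see this take $s=(\phi,\phi\qj)_+$.
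\item If $h_n\to h$, then quaternionic twisted eigenspinors for $h_n$ with unit $L^2$-norm and bounded eigenvalues have a subsequence which converges to one for $h$. Indeed, the monodromies subconverge. Multiplying by functions $\exp(\beta_ia_{i,n})$ with $a_{i,n}\to0$ in $\im\Hq$ we can make them equal, and then elliptic estimates apply.
\end{itemize}

In positive genus there is no meromorphic function with a single simple pole. We use an abelian integral instead and absorb its periods in the monodromy.

\begin{theorem}\label{thm:nozeros}
If $\Lambda(h)>0$, then a ground state has no zeros.
\end{theorem}
\begin{proof}
Let $\phi$ be a ground state and $\lambda=\Lambda(h)$. The form $Q$ of \eqref{eq:Q} is nonnegative on Lipschitz twisted spinors with values in $\Sp^+$, for every monodromy. Put $\psi=(\phi,\phi\qj)$, so that
\[\psi_+=(\phi_+,\phi_-\qj),\qquad\psi_-=(\phi_-,\phi_+\qj).\]
Pointwise we have $\lvert\psi_+\rvert=\lvert\psi_-\rvert=\lvert\phi\rvert$. Since $e_2$ acts skew-adjointly,
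\[(\psi_-,e_2\cdot\psi_+)=(\phi_-,e_2\cdot\phi_+)+(e_2\cdot\phi_-,\phi_+)=0 .\]
For a function $v$ with values in $\C^2$, \eqref{eq:cleibniz} gives $D(\psi_+\otimes v)=\lambda\psi_-\otimes v+e_2\cdot\psi_+\otimes\bar\partial v$. Together these identities imply
\begin{equation}\label{eq:groundstate}
\lvert D(\psi_+\otimes v)\rvert^2-\lambda^2\lvert\psi_+\otimes v\rvert^2=\lvert\phi\rvert^2\lvert\bar\partial v\rvert^2 .
\end{equation}

Suppose that $\phi(p)=0$. We may assume that $p$ lies on none of the $c_i$ and that all $\beta_i$ vanish near $p$. There is an abelian differential whose only singularity is a double pole at $p$ and whose periods along $c_1,\dots,c_g$ vanish. Its primitive $u$ is a meromorphic function on $M'$ with a simple pole at $p$ and constant jumps $t_i$ across the $c_i$. With $w=\sum_it_i\beta_i$ the function $u-w$ has no jumps. Define
\[v_\epsilon=\big(1,\ \epsilon(u-w)\big)\,\exp\begin{pmatrix}0&\epsilon w\\-\epsilon\overline w&0\end{pmatrix}.\]
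Across each $c_i$ this row is multiplied by a constant unitary matrix. It equals $(1,\epsilon u)$ near $p$, and elsewhere it equals $(1,\epsilon u)+O(\epsilon^2)$ in $C^1$. Hence $s_\epsilon=\psi_+\otimes v_\epsilon$ is a twisted spinor of rank four. It is Lipschitz by the first part of \cref{lem:test}, whose proof is local. Since $\bar\partial v_\epsilon=O(\epsilon^2)$ and $\bar\partial v_\epsilon=0$ near $p$, \eqref{eq:groundstate} yields
\[Q(s_\epsilon)=O(\epsilon^4).\]

Choose a disc in the interior of $M'$ on which $\phi_-\ne0$ and $\partial u\ne0$, and let $\tau$ be a section of $\Sp^+$ supported in it. Regard $\tau$ as a twisted spinor by placing it in the component in which $s_\epsilon$ equals $\epsilon\phi_+u+O(\epsilon^2)$. The Cauchy--Schwarz inequality for the nonnegative form $Q$ gives
\[\epsilon\,Q(\phi_+u,\tau)+O(\epsilon^2)=Q(s_\epsilon,\tau)=O(\epsilon^2).\]
So $Q(\phi_+u,\tau)=0$ for all $\tau$, that is, $(D^2-\lambda^2)(\phi_+u)=0$ on the disc. This contradicts the formula in the second part of \cref{lem:test}.
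\end{proof}

\subsection{The Inequality of Hijazi and Montiel}
The next proposition is due to Hijazi and Montiel \cite{HM} in the untwisted case. A flat twist changes nothing in their argument, which we include for completeness.

\begin{proposition}\label{prop:HM}
Let $G$ be a metric on $N$ with scalar curvature $R\ge0$ and mean convex boundary. Let $h$ be conformal to $\I=G|_M$, and let $\mu>0$.
\begin{enumerate}
\item If $H^2\,\I\ge\mu^2h$, then $\Lambda(h)\ge\mu$.
\item If $H^2\,\I=\mu^2h$ and a twisted spinor satisfies $D\psi=\mu\psi$, then $(H/\mu)^{1/2}\psi$ is the boundary value of a row of parallel spinors on $\tilde N$.
\end{enumerate}
\end{proposition}
\begin{proof}
Spinors on $N$ restrict to spinors on $M$, with $\nu$ the outer normal. Let $D_N$ and $D_\I$ be the Dirac operators of $G$ and $\I$, both twisted by a flat Hermitian bundle over $N$. The spinorial Reilly formula \cite{HMZ} reads
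\begin{equation}\label{eq:reilly}
\int_N\lvert\nabla\Psi\rvert^2+\tfrac R4\lvert\Psi\rvert^2-\lvert D_N\Psi\rvert^2=\int_M(D_\I\Psi,\Psi)-H\lvert\Psi\rvert^2 .
\end{equation}
The conditions $\Psi_+|_M=0$ and $\Psi_-|_M=0$ are mutually adjoint elliptic boundary conditions for $D_N$ \cite{HMR,BB}. If $D_N\Psi=0$, then Green's formula gives $\int_M(\nu\cdot\Psi,\Psi)=0$, which means $\int_M\lvert\Psi_+\rvert^2=\int_M\lvert\Psi_-\rvert^2$. Under either boundary condition $\Psi$ therefore vanishes on $M$, and by \eqref{eq:reilly} it vanishes everywhere. Consequently every twisted spinor $s'$ with values in $\Sp^+$ extends to a smooth $\Psi$ with $D_N\Psi=0$ and $\Psi_+|_M=s'$.

For this extension $\int_M(D_\I\Psi,\Psi)=2\re\int_M(D_\I s',\Psi_-)$. Completing the square in \eqref{eq:reilly} we find
\begin{equation}\label{eq:square}
\int_M\frac{\lvert D_\I s'\rvert^2}{H}-H\lvert s'\rvert^2=\int_N\lvert\nabla\Psi\rvert^2+\tfrac R4\lvert\Psi\rvert^2+\int_M\frac{\lvert D_\I s'-H\Psi_-\rvert^2}{H}\ \ge0 .
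\end{equation}
Write $h=e^{2u}\I$ and $s'=e^{u/2}s$, so that $\mu e^u\le H$. By \eqref{eq:conformal},
\begin{align*}
\lVert Ds\rVert^2&=\int_Me^{-u}\lvert D_\I s'\rvert^2\,\dif A_\I\ge\mu\int_M\frac{\lvert D_\I s'\rvert^2}{H}\,\dif A_\I\\
&\ge\mu\int_MH\lvert s'\rvert^2\,\dif A_\I\ge\mu^2\lVert s\rVert^2 .
\end{align*}
This proves the first claim. In the situation of the second claim, equality holds throughout for $s=\psi_+$. Then \eqref{eq:square} shows that $\Psi$ is parallel and that $D_\I s'=H\Psi_-$. As $e^u=H/\mu$ and $\psi_-=\mu^{-1}Ds$, the last equation says $\Psi_-=e^{u/2}\psi_-$.
\end{proof}

\section{A flat realization of the boundary metric}\label{sec:realization}
\begin{definition}
A \emph{realization} of a metric $h$ on $M$ is a flat metric $G$ on $N$ whose boundary satisfies \eqref{eq:problem} for some constant $\lambda>0$. Two realizations are \emph{equivalent} if they differ by a constant factor and a diffeomorphism of $N$ which fixes $M$ pointwise.
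\end{definition}

A flat metric $G$ has a parallel unit spinor $\Phi$ on $\tilde N$. The closed form $\langle\Phi,X\cdot\Phi\rangle$ integrates to the developing map $F:\tilde N\to\R^3$. This is a local isometry, and it is equivariant with respect to a homomorphism $\alpha$ from $\Gamma$ to the group of rigid motions, the holonomy. On the boundary $D_\I\Phi=H\Phi$. If $G$ is a realization, it follows from \eqref{eq:conformal} that
\[\phi=(\lambda/H)^{1/2}\,\Phi|_{\tilde M}\]
is a quaternionic twisted spinor for $h$ with $D\phi=\lambda\phi$ and $\omega_\phi=\dif F|_{\tilde M}$. We call $\phi$ the \emph{spinor of} $G$. After scaling $G$ we can assume $\lVert\phi\rVert_{L^2}=1$, and then we call $G$ \emph{normalized}.

\subsection{The Boundary and its Periods}
\begin{proposition}\label{prop:boundary}
Let $G$ be a realization of $h$ with spinor $\phi$. Then $\lambda=\Lambda(h)$, and the ground states are exactly the spinors $\phi q$ with $q\in\Hq\setminus\{0\}$. In particular all normalized realizations of $h$ induce the same first and second fundamental forms on $M$.
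\end{proposition}
\begin{proof}
We have $\lambda\ge\Lambda(h)$ because $\lambda$ is an eigenvalue, and $\lambda\le\Lambda(h)$ by \cref{prop:HM}. For a ground state $\phi'$, apply the second part of that proposition to $(\phi',\phi'\qj)$. It shows that $(H/\lambda)^{1/2}\phi'$ is the boundary value of a parallel spinor $\Phi q$. The spinors of two normalized realizations thus differ by a unit quaternion, and the corresponding immersions of $\tilde M$ differ by a rigid motion.
\end{proof}

To go in the opposite direction we need spinors without periods. They are obtained by varying the monodromy. Let $\mu(h)$ be the infimum of $\lVert D\phi\rVert/\lVert\phi\rVert$ over all nonzero quaternionic twisted spinors.

\begin{lemma}\label{lem:periods}
There is a quaternionic twisted spinor $\phi\ne0$ with $D\phi=\mu(h)\phi$. If $\mu(h)>0$, then $\omega_\phi$ is exact on $\tilde M$.
\end{lemma}
\begin{proof}
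For a fixed monodromy the spectrum is symmetric, because $\nu$ anticommutes with $D$. So the infimum for that monodromy is the least nonnegative eigenvalue. Compactness of eigenspinors now gives $\phi$.

For $a\in\im\Hq$ the spinors $\phi_t=\phi\exp(t\beta_ia)$ are again quaternionic twisted spinors, with $\rho_i$ replaced by $\rho_i\exp(ta)$, and they have the same norm as $\phi$. By \eqref{eq:leibniz},
\[D\phi_t=\big(\mu(h)\phi+t\,\nu\cdot\operatorname{grad}\beta_i\cdot\phi\,a\big)\exp(t\beta_ia).\]
Since $\phi$ is a minimizer,
\[0=\frac{\dif}{\dif t}\Big|_{t=0}\lVert D\phi_t\rVert^2=2\mu(h)\re\Big(\int_{M'}\dif\beta_i\wedge\omega_\phi\;a\Big)=\pm2\mu(h)\re\Big(\int_{c_i^+}\omega_\phi\;a\Big).\]
As $a$ is arbitrary, the period along $c_i$ vanishes. The periods along the other lifts of $c_i$ are rotations of this one.
\end{proof}

\subsection{Deformation and Compactness}
\begin{lemma}\label{lem:open}
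Let $G$ be a normalized realization of $h$, and let $h_n\to h$. Then for large $n$ there are normalized realizations $G_n$ of $h_n$ with $G_n\to G$.
\end{lemma}
\begin{proof}
Let $\phi$ be the spinor of $G$. Let $\phi_n$ be the spinor of \cref{lem:periods} for $h_n$, scaled to unit norm. The function $\mu$ is upper semicontinuous, and $\mu(h)\le\lambda=\Lambda(h)$. Hence every subsequential limit of the $\phi_n$ is an eigenspinor with eigenvalue at most $\Lambda(h)$, that is, a ground state. By \cref{prop:boundary} we may multiply the $\phi_n$ by unit quaternions so that $\phi_n\to\phi$ and $\mu(h_n)\to\lambda$.

For large $n$, \cref{lem:periods,lem:weierstrass} give immersions $f_n:\tilde M\to\R^3$ with $H_n>0$ and $H_n^2\,\I_n=\mu(h_n)^2h_n$. With suitable constants of integration $f_n\to F|_{\tilde M}$. The $f_n$ are equivariant with respect to homomorphisms $\alpha_n$ from $\Gamma$ to the rigid motions, and $\alpha_n(\gamma)\to\alpha(\gamma)$ for every $\gamma$.

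We extend $f_n$ by the usual argument of Ehresmann and Thurston. Take a compactly supported function $b$ on $\tilde N$ with $\sum_\gamma b\circ\gamma^{-1}=1$, and put
\[F_n'(x)=\sum_{\gamma\in\Gamma}b(\gamma^{-1}x)\;\alpha_n(\gamma)\big(F(\gamma^{-1}x)\big).\]
This map is $\alpha_n$-equivariant and converges to $F$. The difference $f_n-F_n'|_{\tilde M}$ tends to zero and is equivariant under the linear part of $\alpha_n$. Extend it to $\tilde N$ with a cutoff in an invariant collar, and add it to $F_n'$. We obtain $\alpha_n$-equivariant maps $F_n\to F$ with $F_n|_{\tilde M}=f_n$. For large $n$ they are local diffeomorphisms, and the pullback of the Euclidean metric descends to the required $G_n$.
\end{proof}

The next lemma is the place where the nodal theorem enters.

\begin{lemma}\label{lem:compact}
Let $G_n$ be normalized realizations of metrics $h_n\to h$ with $\inf_n\Lambda(h_n)>0$. After passing to a subsequence and applying diffeomorphisms which fix $M$ pointwise, the $G_n$ converge to a normalized realization of $h$.
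\end{lemma}
\begin{proof}
The spinors $\phi_n$ of the $G_n$ have eigenvalues $\Lambda(h_n)$, and these are bounded by upper semicontinuity. So a subsequence converges to an eigenspinor $\phi$ for $h$ of unit norm, with eigenvalue $\lambda=\lim\Lambda(h_n)>0$. Upper semicontinuity gives $\lambda\le\Lambda(h)$, hence $\phi$ is a ground state. By \cref{thm:nozeros} it has no zeros. By \cref{lem:weierstrass} the fundamental forms $\I_n,\II_n$ therefore converge to a metric $\I$ and a form $\II$ satisfying \eqref{eq:problem}. In particular the principal curvatures are bounded in absolute value by some $\kappa$, and $H_n\ge H_0>0$.

The inner normal exponential map of $G_n$ embeds $M\times[0,1/\kappa)$. This is a case of Howard's rolling theorem \cite{Howard}, and the reason is as follows. Otherwise, at the first distance $t<1/\kappa$ at which injectivity fails, two sheets of the inner parallel surface touch with opposite normals. Write them as graphs $u_1\le u_2$ over the common tangent plane. Inner parallel surfaces remain mean convex, so $\Delta u_1>0>\Delta u_2$ at the point of contact, which is impossible.

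Applying diffeomorphisms we may thus assume that the normal coordinates of all $G_n$ define the same collar $M\times[0,\delta]$, with $\delta=1/(2\kappa)$. On it $G_n$ is given by the formula for parallel surfaces in terms of $\I_n$ and $\II_n$, so it converges. Every inner normal geodesic has a focal point within distance $1/H_0$. So every point of $N$ is within this distance of $M$, and the diameters are bounded.

Glue a second copy $N'$ of $N$ to $N$ along $M$. Using the same formula on an outer collar and a cutoff, extend the $G_n$ to metrics $\hat G_n$ on the closed manifold $\hat N=N\cup N'$ which converge on $K=N'\cup(M\times[0,\delta])$. These metrics have uniformly bounded diameter and uniformly bounded covariant derivatives of curvature of every order, and their volumes are bounded below. By the Cheeger--Gromov compactness theorem \cite[Ch.~11]{Petersen} there are diffeomorphisms $\chi_n$ of $\hat N$ such that a subsequence of $\chi_n^*\hat G_n$ converges.

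On the interior of $K$ the maps $\chi_n^{-1}$ are isometric embeddings with respect to convergent metrics. So they subconverge on a neighbourhood of $N'$ to an embedding $\iota$. Composing $\chi_n$ with diffeomorphisms that converge to the identity, we arrange $\chi_n^{-1}=\iota$ on $N'$ for all $n\ge n_0$. Then $\chi_n\circ\chi_{n_0}^{-1}$ restricts to a diffeomorphism of $N$ which fixes $M$, and the pullbacks of the $G_n$ converge. The limit is flat and has the fundamental forms $\I$ and $\II$.
\end{proof}

\begin{lemma}\label{lem:local}
Let $G_n$ and $G_n'$ be normalized realizations of the same metrics $h_n$. If both sequences converge to the same metric, then $G_n$ and $G_n'$ are equivalent for large $n$.
\end{lemma}
\begin{proof}
By \cref{prop:boundary} we can choose the developing maps $F_n,F_n'$ so that they agree on $\tilde M$ and converge to the same limit. They then have the same holonomy. For large $n$ and every $x\in\tilde N$ there is a unique point $\chi_n(x)$ near $x$ with $F_n'(\chi_n(x))=F_n(x)$. Away from the boundary this is the inverse function theorem. Near the boundary it holds because the two maps coincide when each is written in its own normal coordinates. The map $\chi_n$ commutes with $\Gamma$, fixes $\tilde M$ and is $C^1$-close to the identity. So it descends to a diffeomorphism of $N$ with $\chi_n^*G_n'=G_n$.
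\end{proof}

\subsection{The Existence Theorem}
Call a metric $h$ \emph{uniquely realizable} if it has exactly one realization up to equivalence.

\begin{proposition}\label{prop:clopen}
Let $(h_t)$ be a continuous family of metrics on $M$, parametrized by a metrizable space, such that $\Lambda(h_t)$ is locally bounded below by positive constants. Then the set of $t$ for which $h_t$ is uniquely realizable is open and closed.
\end{proposition}
\begin{proof}
Let $h_n\to h$ be a convergent sequence in the family. All realizations below are normalized.

Suppose that $h$ is uniquely realizable. By \cref{lem:open}, $h_n$ has a realization for large $n$. If infinitely many $h_n$ had two inequivalent ones, then by \cref{lem:compact} both sequences would subconverge, up to diffeomorphisms, to the realization of $h$. This contradicts \cref{lem:local}.

Suppose that all $h_n$ are uniquely realizable. By \cref{lem:compact}, $h$ has a realization. Given two of them, $G$ and $G'$, \cref{lem:open} provides realizations $G_n\to G$ and $G_n'\to G'$ of $h_n$. These are related by isometries which fix $M$, and a subsequence of the isometries converges to an equivalence between $G$ and $G'$.
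\end{proof}

\begin{lemma}\label{lem:start}
If $N$ is embedded in $\R^3$ with mean convex boundary, then $H^2\,\I$ is uniquely realizable.
\end{lemma}
\begin{proof}
The Euclidean metric is a realization. By \cref{prop:boundary}, the developing map of any other one agrees on $\tilde M$ with the given embedding, up to a similarity. So its holonomy is trivial, and it descends to an orientation preserving immersion $N\to\R^3$ which extends the embedding of $M$. The number of preimages of a point not on $M$ is the winding number of $M$ around it, which is one inside and zero outside. Hence the immersion is a diffeomorphism onto the given domain.
\end{proof}

Such embeddings exist in every genus, as thin neighbourhoods of graphs \cite{LM}. The last ingredient is the following theorem of Carlotto and Li \cite{CL}: \emph{on a compact connected orientable $3$-manifold with boundary, the space of metrics with positive scalar curvature and mean convex boundary is either empty or has a path-connected quotient by the diffeomorphism group.}

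\begin{theorem}\label{thm:main}
Let $N$ be a handlebody and $h$ a Riemannian metric on $M=\partial N$. The following are equivalent.
\begin{enumerate}
\item There is a metric $G$ on $N$ with nonnegative scalar curvature and mean convex boundary such that $G|_M$ is conformal to $h$.
\item There is a flat metric on $N$ whose boundary satisfies $H>0$ and $H^2\,\I=\lambda^2h$ for a constant $\lambda>0$.
\end{enumerate}
In this case $\lambda=\Lambda(h)$, and the flat metric is unique up to scaling and diffeomorphisms fixing $M$ pointwise. If $h$ is the metric $H^2\,\I$ of a metric $G$ as in the first condition, then $\lambda\ge1$, with equality if and only if $G$ is flat.
\end{theorem}
\begin{proof}
The second condition implies the first. For the converse let $\mathcal M$ be the space of metrics on $N$ with positive scalar curvature and mean convex boundary. If $G$ is as in the first condition, solve $-\Delta v=1$ with $v|_M=0$. For small $\epsilon>0$ the metric $(1+\epsilon v)^4G$ lies in $\mathcal M$ and has the same restriction to $M$. So it suffices to show that all members of the family
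\[h_{G,u}=e^{2u}G|_M,\qquad(G,u)\in\mathcal M\times C^\infty(M),\]
are uniquely realizable.

By \cref{prop:HM} we have $\Lambda(h_{G,u})\ge\min_M(e^{-u}H)$, so \cref{prop:clopen} applies. Since $C^\infty(M)$ is connected, the uniquely realizable members form a set $\mathcal M_0\times C^\infty(M)$ with $\mathcal M_0$ open and closed in $\mathcal M$. The set $\mathcal M_0$ is invariant under all diffeomorphisms of $N$. It is not empty, by \cref{lem:start} and the above perturbation applied to the Euclidean metric. The theorem of Carlotto and Li now gives $\mathcal M_0=\mathcal M$.

We have $\lambda=\Lambda(h)$ by \cref{prop:boundary}. If $h$ is the metric $H^2\,\I$ of $G$, then $\lambda\ge1$ by \cref{prop:HM}. In case of equality, the second part of that proposition, applied to a ground state, gives a nonzero $G$-parallel spinor on $\tilde N$. Then $G$ is Ricci flat and hence flat. Conversely, a flat $G$ is itself a realization with $\lambda=1$.
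\end{proof}

\begin{remark}
In genus zero the first condition always holds, by the uniformization theorem. It also always holds in genus one, since every conformal class on the boundary of a solid torus is that of a round solid cylinder modulo a screw motion. In higher genus it cannot be dropped. A hyperelliptic surface of genus three has an even spin structure with harmonic spinors. This spin structure extends over a suitable handlebody, and for that handlebody $\Lambda(h)=0$.
\end{remark}

\begin{remark}
The last statement of the theorem says that every mean convex metric of nonnegative scalar curvature on a handlebody can be replaced by a flat one. The conformal class of the boundary stays the same, and its mean curvature half-density is multiplied by a constant $\lambda\ge1$. In the comparison theorem of Shi and Tam \cite{ST} the flat reference comes from Weyl's problem and requires positive Gauss curvature. No such assumption is needed here.
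\end{remark}

\section{The connection between metrics and mean convex spheres}\label{sec:spheres}
When $N$ is the ball, the developing map is defined on $N$ itself, and realizations are closed surfaces in $\R^3$.

\begin{definition}
An immersion $f:S^2\to\R^3$ is \emph{Alexandrov embedded} if it extends to an orientation preserving immersion of the closed ball. Let $\mathcal A$ be the space of all such $f$ which are mean convex with respect to the outer normal, and let $\mathrm{Sim}$ be the group of orientation preserving similarities of $\R^3$.
\end{definition}

\begin{theorem}\label{thm:sphere}
Let $h$ be any Riemannian metric on $S^2$, and let $\phi$ be its first eigenspinor. Then a primitive $f$ of $\omega_\phi$ belongs to $\mathcal A$ and satisfies
\[H^2\,\I=\lambda_1(h)^2\,h .\]
Up to $\mathrm{Sim}$ it is the only element of $\mathcal A$ for which $H^2\,\I$ is a constant multiple of $h$.
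\end{theorem}
\begin{proof}
For $g=0$ there is no monodromy, so $\Lambda=\lambda_1$ is positive and continuous on the convex set of all metrics. The round metric is uniquely realizable by \cref{lem:start}. Hence every metric is, by \cref{prop:clopen}. (The theorem of Carlotto and Li is not needed here.) Realizations are the pullbacks of the Euclidean metric by immersions of the ball, and by \cref{prop:boundary} their spinors are the first eigenspinors.
\end{proof}

\begin{corollary}\label{cor:homotopy}
The space $\mathcal A$ is homeomorphic to the product of $\mathrm{Sim}$ with the space of metrics of unit area on $S^2$. In particular it deformation retracts onto the set of rotations of the standard embedding, which is a copy of $\mathrm{SO}(3)$.
\end{corollary}
\begin{proof}
Fix a point $p\in S^2$ and a nonzero tangent vector $X$ at $p$. To $f\in\mathcal A$ assign the metric $H^2\,\I$, rescaled to unit area, together with the unique similarity which carries the triple $(f_0(p),\dif f_0(X),n_0(p))$ of the standard embedding $f_0$ to that of $f$. This map is continuous, and it is bijective by \cref{thm:sphere}. Its inverse is continuous because the first eigenvalue is simple (\cref{cor:sphere}), so that its eigenspace depends continuously on the metric. The metrics of unit area contract to the round one by linear interpolation and rescaling, and $\mathrm{Sim}$ deformation retracts onto $\mathrm{SO}(3)$.
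\end{proof}

\begin{remark}
Buzano, Haslhofer and Hershkovits \cite{BHH} used mean curvature flow with surgery to show that the moduli space of embedded mean convex spheres is path-connected. \Cref{cor:homotopy} determines the full homotopy type for the larger class of Alexandrov embedded spheres. We make no claim that our retraction preserves embeddedness.
\end{remark}

\begin{remark}
In extrinsic terms the theorem reads as follows. Let $f_0:S^2\to\R^3$ be any immersion, with mean curvature $H_0$ and extrinsic Dirac operator $D_{f_0}=D-H_0$ (see \cite{HY}), and let $U$ be any positive function. Let $\lambda$ be the least positive number for which
\[D_{f_0}\phi=(\lambda U-H_0)\,\phi\]
has a nonzero solution. By \eqref{eq:conformal} this is the first eigenvalue problem for the metric $U^2\,\I_0$. So $\phi$ is unique up to a constant factor and has no zeros, and the spin transform $\dif f=\overline\phi\,\dif f_0\,\phi$ is an Alexandrov embedded surface with $H\lvert\dif f\rvert=\lambda U\lvert\dif f_0\rvert$.
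\end{remark}

To sum up, a conformal structure and a positive mean curvature half-density, taken up to a constant factor, are free and complete coordinates on the space of Alexandrov embedded mean convex spheres modulo similarities, and the surface is recovered from a single linear eigenvalue problem. For flat handlebodies of higher genus the same holds over the conformal classes allowed by nonnegative scalar curvature, with the holonomy determined by minimizing the eigenvalue. Whether the discrete operators of \cite{HY} obey a nodal theorem of this kind remains open.

\end{document}
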